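\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\V}{\mathcal V}
\newcommand{\Sol}{\mathbf{Sol}}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\Finp}{\mathbf{Fin}_p}
\newcommand{\ZZ}{\mathbb Z}

\newtheorem{lm}{Lemma}[section]
\newtheorem{tm}[lm]{Theorem}
\newtheorem{prop}[lm]{Proposition}
\newtheorem{cl}[lm]{Corollary}
\newtheorem*{tm*}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[lm]{Definition}
\newtheorem{Ex}[lm]{Example}
\theoremstyle{remark}
\newtheorem{rk}[lm]{Remark}

\begin{document}

\title{Approximation by finite solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group is approximated by finite solvable groups with bi-invariant metrics if and only if it has no non-trivial finitely generated perfect subgroup, and we give a similar criterion for finite $p$-groups. It follows that infinite simple groups, as well as finitely presented groups which are not residually finite, can be approximated by finite $p$-groups. This answers two questions from Thom's 2018 ICM address.
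\end{abstract}

\maketitle

\section*{Introduction}

Sofic groups appeared in the work of Gromov~\cite{Gro} and Weiss~\cite{Wei} on symbolic dynamics. They are the groups whose multiplication tables can be modelled, locally and up to a small error, in symmetric groups with the Hamming metric. Replacing the symmetric groups by a class $\V$ of finite groups, and allowing all bi-invariant metrics, one obtains the notion of a \emph{$\V$-approximated} group. For the class of all finite groups these are the \emph{weakly sofic} groups of Glebsky and Rivera~\cite{GR}, who related them to the closures of products of conjugacy classes in free groups. Glebsky extended this description to other classes in~\cite{G17}.

For smaller classes $\V$ the first results were negative. An example of Howie~\cite{H84} gives a group which cannot be approximated by finite nilpotent groups. Using a theorem of Segal on commutators~\cite{Seg}, Nikolov, Schneider and Thom~\cite{NST} proved that no non-trivial finitely generated perfect group is approximated by the class $\Sol$ of finite solvable groups.

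Less was known in the positive direction. A group whose finitely generated subgroups are residually finite-solvable is $\Sol$-approximated. Wreath products have been used to pass approximations to certain extensions: Holt and Rees~\cite{HR} treat amenable quotients, and Glebsky~\cite{G23} treats residually finite kernels in the weakly sofic case. In his ICM address Thom records two open problems on the size of the class of $\Sol$-approximated groups~\cite[Section~2.2]{Tho}.
\begin{enumerate}
\item Does there exist a non-abelian simple $\Sol$-approximated group?
\item Is every finitely presented $\Sol$-approximated group residually finite-solvable?
\end{enumerate}
He also raises the stronger possibility that all finitely presented groups are $\Sol$-stable.

In this article we settle both problems by determining the class completely.

\begin{tm*}[Theorems~\ref{sol} and~\ref{pgroups}]
Let $\Gamma$ be a group and let $p$ be a prime.
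\begin{enumerate}
\item $\Gamma$ is approximated by finite solvable groups if and only if it has no non-trivial finitely generated perfect subgroup.
\item $\Gamma$ is approximated by finite $p$-groups if and only if every finitely generated subgroup of $\Gamma$ without a quotient of order $p$ is abelian.
\end{enumerate}
\end{tm*}

Thus the obstructions found by Nikolov--Schneider--Thom and by Howie are the only ones. The new part of the theorem is the sufficiency. It needs no amenability or residual finiteness assumption.

The main step is a reduction valid for every non-trivial class $\V$ of finite groups closed under subgroups, quotients and extensions. In Section~\ref{section-reduction} we show that a group which is not $\V$-approximated contains a finitely generated subgroup which is not $\V$-approximated \emph{and has no non-trivial quotient in $\V$}. The proof adapts the tower method, which goes back to Papakyriakopoulos~\cite{Pap} and was applied to locally indicable groups by Howie~\cite{H81,H82}. A tower is usually built from a van Kampen diagram. Here there is no diagram, since the relation under consideration holds only in finite quotients, with conjugating elements that depend on the quotient. We show that such a relation can nevertheless be lifted to a finite covering without changing the total length of the loops involved.

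In Section~\ref{section-applications} we deduce that the first problem has a positive answer and the second one a negative answer.

\begin{tm*}[Theorems~\ref{thompson}, \ref{one-relator} and~\ref{simple}]
The following statements hold.
\begin{enumerate}
\item Thompson's group $F$ is approximated by finite $p$-groups for every prime $p$. Hence so are an infinite simple group, namely $[F,F]$, and a finitely presented group which is not residually finite, namely $F$.
\item Every one-relator group is $\Sol$-approximated.
\item Every $\Sol$-approximated group embeds into a simple $\Sol$-approximated group.
\end{enumerate}
\end{tm*}

In particular, Thompson's group $F$ and all one-relator groups are weakly sofic.

\section{Metric approximation and labelled graphs}

\subsection{Approximated groups}

We write $[a,b]=aba^{-1}b^{-1}$ and denote by $a^G$ the conjugacy class of $a$ in $G$. An \emph{invariant length} on a group $G$ is a function $\ell\colon G\to[0,\infty)$ which is constant on conjugacy classes, vanishes exactly at $1$, and satisfies $\ell(a^{-1})=\ell(a)$ and $\ell(ab)\leq\ell(a)+\ell(b)$. It defines a bi-invariant metric $d(a,b)=\ell(ab^{-1})$.

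Throughout the article $\V$ is a class of finite groups which contains a non-trivial group and is closed under subgroups, quotients and extensions. Such a class contains all finite $p$-groups for at least one prime $p$. The main examples are the class $\Fin$ of all finite groups, the class $\Sol$ of finite solvable groups, and the class $\Finp$ of finite $p$-groups.

\begin{df}[cf.~{\cite[Section~1.2]{Tho}}]
\label{approx}
A group $\Gamma$ is \emph{$\V$-approximated} if there is a function $\delta\colon\Gamma\setminus\{1\}\to(0,\infty)$ with the following property. For every finite $S\subseteq\Gamma$ and every $\varepsilon>0$ there exist $G\in\V$, an invariant length $\ell$ on $G$, and a map $\varphi\colon\Gamma\to G$ such that
\begin{enumerate}
\item $d\big(\varphi(g)\varphi(h),\,\varphi(gh)\big)<\varepsilon$ whenever $g$, $h$, $gh\in S$;
\item $\ell(\varphi(g))\geq\delta(g)$ for all $g\in S\setminus\{1\}$.
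\end{enumerate}
\end{df}

Subgroups of $\V$-approximated groups are $\V$-approximated. Some authors require that $\ell\leq1$, or that $\delta$ is itself a length. By Proposition~\ref{criterion} below these variants define the same class of groups.

\subsection{Dependent systems}

Every edge $e$ of a graph has an origin $o(e)$, a terminus $t(e)$ and an inverse edge $\overline e\neq e$. Loops and multiple edges are allowed. A \emph{path} $c=e_1\ldots e_l$ always has length $|c|=l\geq1$, and need not be reduced. Its inverse is denoted by $\overline c$. A \emph{rose} is a graph with one vertex; its paths are the non-empty words in the petals and their inverses.

A \emph{$G$-labelling} of a graph $Y$ is a map $\alpha$ from the edges of $Y$ to a group $G$ such that $\alpha(\overline e)=\alpha(e)^{-1}$. For a path $c$ as above we put $\alpha(c)=\alpha(e_1)\cdots\alpha(e_l)$.

\begin{df}
A \emph{system} in a finite graph $Y$ is a tuple $\mathbf c=(c_0;\,c_1,\ldots,c_m)$ of closed paths, where $m\geq0$. Its \emph{length} is $\sum_{i=0}^m|c_i|$, and its \emph{support} is the smallest subgraph containing all $c_i$. The system is \emph{$\V$-dependent} if
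\begin{equation}
\label{dep}
\alpha(c_0)\in\alpha(c_1)^G\cdots\alpha(c_m)^G
\end{equation}
for every $G\in\V$ and every $G$-labelling $\alpha$ of $Y$. For $m=0$ the right hand side is $\{1\}$.
\end{df}

The paths need not have a common base point, and $Y$ need not be connected.

\begin{lm}
\label{basic}
Let $Y$ be a finite graph.
\begin{enumerate}
\item Let $\mathbf c$ be a $\V$-dependent system in $Y$, and let $Z$ be a union of connected components of its support which contains $c_0$. Then the paths of $\mathbf c$ lying in $Z$ form a $\V$-dependent system in $Z$.
\item Given finitely many systems in $Y$, none of which is $\V$-dependent, there is a single labelling with values in a group from $\V$ for which~\eqref{dep} fails for all of them.
\end{enumerate}
\end{lm}
\begin{proof}
For~(1), extend a labelling of $Z$ by $1$ on the remaining edges of $Y$. A path of $\mathbf c$ not lying in $Z$ has no edge in $Z$, so it contributes the factor $\{1\}$ to~\eqref{dep}. For~(2), choose a labelling for each system and take their direct product.
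\end{proof}

\subsection{Obstructions}

\begin{df}
A \emph{$\V$-obstruction} in a group $\Gamma$ is a triple $(Y,\mathbf c,\gamma)$, where $\mathbf c$ is a $\V$-dependent system in a finite graph $Y$, and $\gamma$ is a $\Gamma$-labelling of $Y$ such that
$$
\gamma(c_1)=\ldots=\gamma(c_m)=1\quad\text{and}\quad\gamma(c_0)\neq1.
$$
\end{df}

The next statement is a version for graphs of the criterion of Glebsky and Rivera~\cite[Theorem~4.3]{GR}; see also~\cite{G17,NST}. A proof is included in Appendix~\ref{app-criterion}.

\begin{prop}
\label{criterion}
A group $\Gamma$ is $\V$-approximated if and only if there is no $\V$-obstruction in $\Gamma$. In this case one can take $\delta=1$ and $\ell\leq1$ in Definition~\ref{approx}.
\end{prop}

\begin{Ex}
\label{abelian}
Every abelian group $\Gamma$ is $\V$-approximated. Indeed, let $C$ be the abelian group generated by the edges of $Y$ subject to the relations $\overline e=-e$. It is free abelian of finite rank, and every path $c$ has a class $[c]\in C$. Choose $p$ with $\Finp\subseteq\V$. Applying~\eqref{dep} to the tautological labellings with values in $C/p^kC$ for all $k$, we see that a $\V$-dependent system satisfies
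$$
[c_0]=[c_1]+\ldots+[c_m]
$$
in $C$. Any $\Gamma$-labelling induces a homomorphism $C\to\Gamma$, so there is no $\V$-obstruction in $\Gamma$.
\end{Ex}

\section{Reduction to subgroups without quotients in $\V$}
\label{section-reduction}

\subsection{Statement of results}

\begin{tm}
\label{reduction}
A group $\Gamma$ is $\V$-approximated if and only if every finitely generated subgroup of $\Gamma$ which has no non-trivial quotient in $\V$ is $\V$-approximated.
\end{tm}

Call a group \emph{locally $\V$-indicable} if each of its non-trivial finitely generated subgroups has a non-trivial quotient in $\V$. For such a group only the trivial subgroup has to be checked in Theorem~\ref{reduction}.

\begin{cl}
\label{indicable}
Every locally $\V$-indicable group is $\V$-approximated.
\end{cl}

\begin{Ex}\
\label{ex-indicable}
\begin{enumerate}
\item A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\ZZ$. Such a group is $\Finp$-approximated for every prime $p$.
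\item The locally $\Fin$-indicable groups are known as \emph{locally graded} groups. All of them are therefore weakly sofic.
\end{enumerate}
\end{Ex}

\subsection{Lifting to a covering}

Let $\beta$ be a labelling of a finite graph $Y$ with values in a finite group $Q$. The associated covering $Y^\beta$ has vertices $(v,q)$ and edges $(e,q)$, where $v$ is a vertex of $Y$, $e$ is an edge of $Y$ and $q\in Q$. The edge $(e,q)$ runs from $(o(e),q)$ to $(t(e),q\beta(e))$, and its inverse is $(\overline e,q\beta(e))$.

For a path $c$ starting at $v$ we denote by $c^{(q)}$ its lift starting at $(v,q)$. If $c$ is closed and $\beta(c)=1$, then all lifts of $c$ are closed.

\begin{prop}
\label{lifting}
Let $(c_0;\,c_1,\ldots,c_m)$ be a $\V$-dependent system in $Y$, let $Q\in\V$, and let $\beta$ be a $Q$-labelling of $Y$ with $\beta(c_i)=1$ for $1\leq i\leq m$. Then $\beta(c_0)=1$, and there exist $q_1,\ldots,q_m\in Q$ such that
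\begin{equation}
\label{lifted}
\big(c_0^{(1)};\ c_1^{(q_1)},\ldots,c_m^{(q_m)}\big)
\end{equation}
is a $\V$-dependent system in $Y^\beta$.
\end{prop}

\begin{proof}
The first claim is~\eqref{dep} for the labelling $\beta$. Hence all paths in~\eqref{lifted} are closed.

Suppose that none of the finitely many systems~\eqref{lifted} is $\V$-dependent. By Lemma~\ref{basic}\,(2) there are $G\in\V$ and a $G$-labelling $\alpha$ of $Y^\beta$ such that
\begin{equation}
\label{failure}
\alpha\big(c_0^{(1)}\big)\notin\alpha\big(c_1^{(q_1)}\big)^G\cdots\alpha\big(c_m^{(q_m)}\big)^G
\quad\text{for all }q_1,\ldots,q_m\in Q.
\end{equation}

We push $\alpha$ down to $Y$, as in the Kaloujnine--Krasner embedding. Let $W=G\wr Q$ be the group of pairs $(f,b)$ with $f\colon Q\to G$ and $b\in Q$, multiplied by the rule
$$
(f,b)(f',b')=\big(q\mapsto f(q)f'(qb),\ bb'\big).
$$
Since $\V$ is closed under extensions, $W\in\V$. For an edge $e$ of $Y$ put
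$$
\omega(e)=\big(q\mapsto\alpha(e,q),\ \beta(e)\big).
$$
The equality $\alpha(e,q)\,\alpha(\overline e,q\beta(e))=1$ shows that $\omega$ is a $W$-labelling of $Y$. By induction on the length of a path $c$ we get
$$
\omega(c)=\big(u_c,\,\beta(c)\big),\qquad\text{where }u_c(q)=\alpha\big(c^{(q)}\big).
$$
In particular, $\omega(c_i)=(u_{c_i},1)$ for $0\leq i\leq m$.

The original system is $\V$-dependent, so there are $(f_i,b_i)\in W$ with
\begin{equation}
\label{wreath}
(u_{c_0},1)=\prod_{i=1}^m(f_i,b_i)\,(u_{c_i},1)\,(f_i,b_i)^{-1}.
\end{equation}
The multiplication rule gives
$$
(f,b)\,(u,1)\,(f,b)^{-1}=\big(q\mapsto f(q)\,u(qb)\,f(q)^{-1},\ 1\big).
$$
Thus~\eqref{wreath} is an identity in the base group $G^Q$. Its value at $q=1$ is
$$
\alpha\big(c_0^{(1)}\big)=\prod_{i=1}^m f_i(1)\,\alpha\big(c_i^{(b_i)}\big)\,f_i(1)^{-1},
$$
which contradicts~\eqref{failure} for $q_i=b_i$.
\end{proof}

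The lifted system contains only one lift of each path. Its length is therefore the same as that of the original system, however large $Q$ is.

\subsection{The tower argument}

\begin{proof}[Proof of Theorem~\ref{reduction}]
The condition is necessary because approximation passes to subgroups. Conversely, assume that $\Gamma$ is not $\V$-approximated. We will find a finitely generated subgroup $H$ which is not $\V$-approximated and has no non-trivial quotient in $\V$.

{\it Step~1. An extremal obstruction.}
By Proposition~\ref{criterion} there are $\V$-obstructions in $\Gamma$. Let $L$ be the least length of their systems. By Lemma~\ref{basic}\,(1) there is an obstruction $(Y,\mathbf c,\gamma)$ of length $L$ in which $Y$ is the support of $\mathbf c$. Any such $Y$ has at most $L$ vertices, because a closed path $c$ visits at most $|c|$ vertices. Among these obstructions we fix one with the \emph{largest} number of vertices.

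The graph $Y$ is connected. Otherwise Lemma~\ref{basic}\,(1), applied to the component containing $c_0$, would give an obstruction of length less than $L$.

{\it Step~2. The subgroup $H$.}
Choose a spanning tree $T$ of $Y$ and a root. For a vertex $v$ let $g_v$ be the value of $\gamma$ on the geodesic in $T$ from the root to $v$, with $g_v=1$ at the root. Replace $\gamma$ by the labelling
$$
e\mapsto g_{o(e)}\,\gamma(e)\,g_{t(e)}^{-1}.
$$
This conjugates each $\gamma(c_i)$, so we still have an obstruction, and now $\gamma(e)=1$ for all edges of $T$.

Let $H\leq\Gamma$ be generated by the finitely many labels $\gamma(e)$. Then $(Y,\mathbf c,\gamma)$ is a $\V$-obstruction in $H$. By Proposition~\ref{criterion}, $H$ is not $\V$-approximated.

{\it Step~3. Quotients of $H$.}
Let $\pi\colon H\to Q$ be a surjective homomorphism with $Q\in\V$, and put $\beta=\pi\circ\gamma$. Proposition~\ref{lifting} gives a $\V$-dependent system $\mathbf c'$ in $Y^\beta$ which consists of one lift of each path of $\mathbf c$. Let $Y'$ be its support, labelled by $\gamma'(e,q)=\gamma(e)$. The value of $\gamma'$ on the lift of $c_i$ is $\gamma(c_i)$. Hence $(Y',\mathbf c',\gamma')$ is a $\V$-obstruction in $\Gamma$ of length $L$, by Lemma~\ref{basic}\,(1).

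Since $Y$ is the support of $\mathbf c$, the projection $Y'\to Y$ is surjective on vertices and on edges. By the choice made in Step~1, $Y'$ has no more vertices than $Y$. Therefore $Y'$ has exactly one vertex $(v,s(v))$ over each vertex $v$ of $Y$. Every edge $e$ of $Y$ has a lift in $Y'$, and the end points of this lift give
$$
s(t(e))=s(o(e))\,\beta(e).
$$
As $\beta$ is trivial on the spanning tree $T$, the function $s$ is constant. Then $\beta(e)=1$ for all edges $e$. These elements generate $Q$, so $Q$ is trivial.
\end{proof}

\section{Solvable groups and $p$-groups}

\subsection{Statement of results}

\begin{tm}
\label{sol}
A group is $\Sol$-approximated if and only if it has no non-trivial finitely generated perfect subgroup.
\end{tm}

\begin{tm}
\label{pgroups}
Let $p$ be a prime. A group is $\Finp$-approximated if and only if each of its finitely generated subgroups without a quotient of order $p$ is abelian.
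\end{tm}

\begin{Ex}
A finite group is $\Finp$-approximated if and only if it has an abelian normal subgroup of $p$-power index. Indeed, the smallest normal subgroup of $p$-power index has no quotient of order $p$, and it contains every other subgroup with this property. Thus $S_3$ is approximated by finite $2$-groups, whereas $S_4$ is not approximated by finite $p$-groups for any $p$.
\end{Ex}

\subsection{The solvable case}

We will use the following result of~\cite{NST}; see also~\cite[Section~2.2]{Tho}.

\begin{tm}[Nikolov--Schneider--Thom]
\label{nst}
Every non-trivial finitely generated $\Sol$-approximated group has a non-trivial abelian quotient.
\end{tm}

\begin{proof}[Proof of Theorem~\ref{sol}]
The necessity follows from Theorem~\ref{nst} applied to subgroups. A finitely generated group which is not perfect has a quotient of prime order. So a group without non-trivial finitely generated perfect subgroups is locally $\Sol$-indicable, and Corollary~\ref{indicable} applies.
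\end{proof}

The proof shows that the $\Sol$-approximated groups are exactly the locally $\Sol$-indicable ones. This class has good closure properties.

\begin{lm}
\label{closure}
The class of locally $\V$-indicable groups contains $\ZZ$ and is closed under subgroups, directed unions, Cartesian products and extensions.
\end{lm}
\begin{proof}
The claims about $\ZZ$, subgroups and directed unions are immediate. A non-trivial finitely generated subgroup of a product has a non-trivial image in some factor. A non-trivial finitely generated subgroup of an extension either has a non-trivial image in the quotient or lies in the kernel.
\end{proof}

\begin{cl}
The class of $\Sol$-approximated groups is closed under extensions.
\end{cl}

\subsection{The case of $p$-groups}

For the necessity in Theorem~\ref{pgroups} we follow the idea of Howie's example~\cite{H84}. It rests on a standard fact, whose proof is recalled in Appendix~\ref{app-nilpotent}.

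\begin{lm}
\label{nilpotent}
Let $P$ be a nilpotent group generated by $a_1,\ldots,a_d$. Then every element of $[P,P]$ has the form $[y_1,a_1]\cdots[y_d,a_d]$ with $y_i\in P$.
\end{lm}

\begin{proof}[Proof of Theorem~\ref{pgroups}]
The sufficiency follows from Theorem~\ref{reduction} and Example~\ref{abelian}.

Conversely, let $H=\langle h_1,\ldots,h_d\rangle$ be a $\Finp$-approximated group without a quotient of order $p$. Let $Y$ be the rose with petals $x_1,\ldots,x_d$, labelled by $\gamma(x_j)=h_j$. The exponent sum vectors modulo $p$ of the relations of $H$ span $\mathbb F_p^{\,d}$, since the quotient of $\mathbb F_p^{\,d}$ by their span is a quotient of $H$. Choose words $r_1,\ldots,r_d$ with $\gamma(r_i)=1$ whose vectors form a basis.

Let $\alpha$ be a labelling of $Y$ with values in a finite $p$-group $G$, and let $P$ be generated by the $\alpha(x_j)$. The elements $a_i=\alpha(r_i)$ generate $P$ modulo its Frattini subgroup $P^p[P,P]$, hence they generate $P$. By Lemma~\ref{nilpotent},
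$$
[P,P]\subseteq a_1^G\,(a_1^{-1})^G\cdots a_d^G\,(a_d^{-1})^G.
$$
Consequently, for all $j$ and $k$ the system
$$
\big(x_jx_k\overline x_j\overline x_k;\ r_1,\overline r_1,\ldots,r_d,\overline r_d\big)
$$
is $\Finp$-dependent. Proposition~\ref{criterion} gives $[h_j,h_k]=1$, so $H$ is abelian.
\end{proof}

\section{Simple groups and finitely presented groups}
\label{section-applications}

\subsection{Statement of results}

Thompson's group $F$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many break points, all of them dyadic, and with slopes in $2^{\ZZ}$. It is finitely presented, and $[F,F]$ is an infinite simple group~\cite[Sections~3 and~4]{CFP}. In particular, every homomorphism from $F$ to a finite group kills $[F,F]$.

\begin{tm}
\label{thompson}
For every prime $p$ the group $F$ is $\Finp$-approximated. Hence there exist an infinite simple $\Finp$-approximated group, and a finitely presented $\Finp$-approximated group which is not residually finite.
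\end{tm}

Since $\Finp\subseteq\Sol$, this solves both problems stated in the Introduction. The next two theorems provide many more examples.

\begin{tm}
\label{one-relator}
Every one-relator group is $\Sol$-approximated. Every torsion-free one-relator group is $\Finp$-approximated for all primes $p$.
\end{tm}

\begin{tm}
\label{simple}
Every locally $\V$-indicable group $\Gamma$ embeds into an infinite simple locally $\V$-indicable group, which can be chosen countable if $\Gamma$ is countable. In particular, every $\Sol$-approximated group embeds into an infinite simple $\Sol$-approximated group.
\end{tm}

\begin{rk}
By Theorem~\ref{nst} none of these simple groups is finitely generated. Next, a finitely presented group which is both $\V$-approximated and $\V$-stable in the sense of~\cite[Section~1.2]{Tho} is residually finite, as observed there. So $F$ is not $\Sol$-stable, and not even $\Finp$-stable.
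\end{rk}

\subsection{Thompson's group and one-relator groups}

\begin{proof}[Proof of Theorem~\ref{thompson}]
By Example~\ref{ex-indicable} it suffices to recall the well-known argument showing that $F$ is locally indicable. Let $H\leq F$ be non-trivial and finitely generated, and let $a<1$ be the largest number such that $H$ fixes $[0,a]$ pointwise. The binary logarithm of the right derivative at $a$ is a homomorphism $H\to\ZZ$. If it were zero, the finitely many generators of $H$ would all be the identity on some interval $[a,a+\varepsilon]$, contrary to the choice of $a$.
\end{proof}

For one-relator groups we need two classical results. Let $r$ be a non-trivial element of the free group on a set $X$ which is not a proper power. Then $\langle X\mid r\rangle$ is locally indicable, by Brodski\u{\i}~\cite{Bro} and Howie~\cite{H82}. For $k\geq2$ the element $r$ has order $k$ in $\langle X\mid r^k\rangle$, and its normal closure is a free product of cyclic groups, by Fischer, Karrass and Solitar~\cite{FKS}.

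\begin{proof}[Proof of Theorem~\ref{one-relator}]
A torsion-free one-relator group is free or has the form $\langle X\mid r\rangle$ with $r$ as above. It is locally indicable, so Example~\ref{ex-indicable} applies.

The remaining groups $\langle X\mid r^k\rangle$ map onto $\langle X\mid r\rangle$ with kernel a free product of cyclic groups. By the Kurosh subgroup theorem, a non-trivial subgroup of this kernel is again a free product of cyclic groups, and so has a quotient of prime order. Now use Lemma~\ref{closure} and Corollary~\ref{indicable}.
\end{proof}

\begin{Ex}
Baumslag's group $\langle a,t\mid (tat^{-1})\,a\,(tat^{-1})^{-1}=a^2\rangle$ is not cyclic, but all its finite quotients are cyclic~\cite{Bau}. By Theorem~\ref{one-relator} it is approximated by finite $p$-groups for every $p$. Thus the second problem has a negative answer already for one defining relation.
\end{Ex}

\subsection{Embedding into simple groups}

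The construction below uses the wreath powers of P.~Hall~\cite{Hal62}, cf.~also~\cite{Hal63}.

\begin{lm}
\label{hall}
Every locally $\V$-indicable group $\Gamma$ embeds into a locally $\V$-indicable group $\Gamma^*$ such that the normal closure in $\Gamma^*$ of any non-trivial element of $\Gamma$ contains $\Gamma$. If $\Gamma$ is countable, then so is $\Gamma^*$.
\end{lm}

\begin{proof}
{\it Step~1.} Consider the semidirect product $\Gamma^{\ZZ}\rtimes\langle\tau\rangle$, where $\tau$ has infinite order and $(\tau f\tau^{-1})(n)=f(n+1)$. For $g\in\Gamma$ let $f_g(n)=g^n$, and let $A$ be generated by $\tau$ and all $f_g$. The commutator $[\tau,f_g]$ is the constant function with value $g$. Identifying $\Gamma$ with the constant functions, we get $\Gamma\leq[A,A]$. The group $A$ is locally $\V$-indicable by Lemma~\ref{closure}.

{\it Step~2.} Let $\Omega$ be the set of finitely supported maps $x\colon\ZZ\to A$. For $a\in A$ and $i\in\ZZ$ let $a_i$ be the permutation of $\Omega$ which replaces $x(i)$ by $a\,x(i)$ if $x(j)=1$ for all $j>i$, and fixes $x$ otherwise. The map $a\mapsto a_i$ is an injective homomorphism; denote its image by $A_i$. The shift $(\sigma x)(j)=x(j-1)$ satisfies $\sigma a_i\sigma^{-1}=a_{i+1}$. We put $\Gamma^*=\langle A_0,\sigma\rangle$ and embed $\Gamma$ by $g\mapsto g_0$. This group is countable if $\Gamma$ is.

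For $i\leq j$ let $W_{i,j}=\langle A_i,\ldots,A_j\rangle$, and suppose that $i<j$. An element of $W_{i,j}$ does not change the coordinates below $i$. It multiplies $x(i)$ on the left by an element of $A$ which depends only on the tail $(x(k))_{k>i}$, and it induces a permutation of the set of tails. On this set $A_i$ acts trivially and $W_{i+1,j}$ acts faithfully. We obtain a surjection $W_{i,j}\to W_{i+1,j}$ whose kernel embeds into a Cartesian power of $A$.

By Lemma~\ref{closure} and induction on $j-i$, all $W_{i,j}$ are locally $\V$-indicable, and hence so is their union $W$. It is normal in $\Gamma^*$. Each element of $W$ changes only the coordinates in a fixed finite interval, so no non-trivial power of $\sigma$ lies in $W$. Thus $\Gamma^*/W\cong\ZZ$, and $\Gamma^*$ is locally $\V$-indicable.

{\it Step~3.} Let $N$ be a normal subgroup of $\Gamma^*$ containing $g_0$ for some $g\neq1$. The group $A_{-1}$ is supported on the set
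$$
U=\{x\in\Omega\mid x(j)=1\text{ for all }j\geq0\},
$$
and $g_0U\cap U=\emptyset$. Hence $g_0A_{-1}g_0^{-1}$ commutes with $A_{-1}$. For $a$, $b\in A_{-1}$ we get
$$
[a,b]=\big[a\cdot g_0a^{-1}g_0^{-1},\,b\big]=\big[[a,g_0],\,b\big]\in N.
$$
Conjugating by $\sigma$, we conclude that $N$ contains $[A_0,A_0]$, and therefore $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
Put $\Gamma_0=\Gamma\times\ZZ$ and $\Gamma_{n+1}=\Gamma_n^*$. The union of this chain is infinite and locally $\V$-indicable, and it is countable if $\Gamma$ is. A non-trivial normal subgroup of the union meets $\Gamma_n$ non-trivially for all large $n$, and then contains $\Gamma_n$ by Lemma~\ref{hall}. So the union is simple. The last claim follows from Theorem~\ref{sol}.
\end{proof}

\section*{Appendices}

\renewcommand{\thesection}{A1}
\section{The criterion of Glebsky and Rivera}
\label{app-criterion}

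\begin{proof}[Proof of Proposition~\ref{criterion}]
Suppose that $\Gamma$ is $\V$-approximated and that $(Y,\mathbf c,\gamma)$ is a $\V$-obstruction in $\Gamma$. Let $S$ consist of $1$, the labels of all edges, and the values of $\gamma$ on all initial segments of the paths $c_i$. For $\varepsilon>0$ take $G$, $\ell$ and $\varphi$ as in Definition~\ref{approx}. Its first condition gives
$$
\ell(\varphi(1))<\varepsilon\quad\text{and}\quad d\big(\varphi(g)^{-1},\,\varphi(g^{-1})\big)<2\varepsilon
$$
for every edge label $g$. Choose one edge $e$ in each pair of mutually inverse edges, and put $\alpha(e)=\varphi(\gamma(e))$, $\alpha(\overline e)=\alpha(e)^{-1}$. By induction along $c_i$ we obtain
$$
d\big(\alpha(c_i),\,\varphi(\gamma(c_i))\big)\leq3|c_i|\,\varepsilon.
$$
In particular, $\ell(\alpha(c_i))\leq(3|c_i|+1)\varepsilon$ for $i\geq1$. By~\eqref{dep} we have $\ell(\alpha(c_0))\leq\sum_{i\geq1}\ell(\alpha(c_i))$, and therefore
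$$
\delta(\gamma(c_0))\leq\ell\big(\varphi(\gamma(c_0))\big)\leq\varepsilon\sum_{i=0}^m\big(3|c_i|+1\big).
$$
This is impossible for small $\varepsilon$.

Conversely, suppose that there is no $\V$-obstruction in $\Gamma$. Fix a finite set $S\subseteq\Gamma$, a number $\varepsilon>0$ and an integer $k>1/\varepsilon$. Let $Y$ be the rose with petals $x_s$, $s\in S$, labelled by $\gamma(x_s)=s$. Let $R$ consist of the paths $x_gx_h\overline x_{gh}$ with $g$, $h$, $gh\in S$, and of their inverses. Consider the finitely many systems
$$
(x_s;\ r_1,\ldots,r_m),\qquad s\in S\setminus\{1\},\quad r_i\in R,\quad0\leq m<k.
$$
None of them is $\V$-dependent, since $\gamma(r_i)=1$ and $\gamma(x_s)\neq1$. By Lemma~\ref{basic}\,(2) there are $G\in\V$ and a $G$-labelling $\alpha$ for which~\eqref{dep} fails for all of them.

For $u\in G$ let $\|u\|$ be the least number of conjugates of elements of $\alpha(R)$ with product $u$, or $\infty$ if there is no such product. Then
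$$
\ell(u)=\min\big(1,\,\|u\|/k\big)
$$
is an invariant length on $G$. Put $\varphi(s)=\alpha(x_s)$ for $s\in S$, and $\varphi=1$ outside $S$. The distances in the first condition of Definition~\ref{approx} are at most $1/k<\varepsilon$. For $s\in S\setminus\{1\}$ the choice of $\alpha$ gives $\|\varphi(s)\|\geq k$, that is, $\ell(\varphi(s))=1$.
\end{proof}

\renewcommand{\thesection}{A2}
\section{Commutators in nilpotent groups}
\label{app-nilpotent}

\begin{proof}[Proof of Lemma~\ref{nilpotent}]
Let $P=P_1\geq P_2\geq\ldots$ be the lower central series. We use induction on the class $c$ of $P$, the case $c\leq1$ being trivial. For $c\geq2$ the subgroup $P_c$ is central, and the commutator map $P_{c-1}\times P\to P_c$ is multiplicative in each argument. Hence every element of $P_c$ has the form $\prod_i[z_i,a_i]$ with $z_i\in P_{c-1}$. By the induction hypothesis for $P/P_c$, any element of $[P,P]$ can then be written as
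$$
\prod_{i=1}^d[y_i,a_i]\cdot\prod_{i=1}^d[z_i,a_i]=\prod_{i=1}^d[y_iz_i,a_i].
$$
Here we used the identity $[yz,a]=y[z,a]y^{-1}[y,a]$ and the fact that the elements $[z_i,a_i]$ are central.
\end{proof}

\end{document}
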